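\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\sm}{\setminus}

\begin{document}
\hbox{Preprint}
\medskip

\title{$\forall\exists^3$ over $\Q$ is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Undecidability, Hilbert's tenth problem, diophantine sets, Enriques surfaces, Selmer groups.}

\begin{abstract}
In 2026 Z.-W. Sun showed that $\forall^9\exists^7$ over $\Q$ is undecidable. We show that four quantifiers suffice: no algorithm decides, given $F\in\Z[x,y_1,y_2,y_3]$, whether
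$$\forall x\in\Q\ \exists y_1,y_2,y_3\in\Q\,[F(x,y_1,y_2,y_3)=0].$$
Thus one cannot decide whether a one-parameter family of surfaces over $\Q$ has a rational point on every rational fibre. The proof uses no definition of $\Z$ in $\Q$. The number $x$ encodes a finite graph through Legendre symbols, and rational points on Enriques surfaces test linear relations in that graph. To produce the points we use the recent $2$-converse theorem for elliptic curves with rational $2$-torsion.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

We say that $\forall^m\exists^n$ over $\Q$ is \emph{undecidable} if no algorithm determines, for an arbitrary integer polynomial $F$, whether
$$\forall x_1,\ldots,x_m\in\Q\ \exists y_1,\ldots,y_n\in\Q\,[F(x_1,\ldots,x_m,y_1,\ldots,y_n)=0].$$
J. Robinson \cite{R49} proved in 1949 that the theory of $\Q$ is undecidable. It is natural to ask how few quantifiers are needed for this.

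After work of B. Poonen \cite{Po}, J. Koenigsmann \cite{K} showed that $\Q\sm\Z$ is diophantine over $\Q$. Counting the unknowns in such a representation gave the undecidability of $\forall^9\exists^{32}$ (G.-R. Zhang and Z.-W. Sun \cite{ZS}), of $\forall^9\exists^{10}$ (N. Daans \cite{Da}), and of $\forall^9\exists^7$ (Sun \cite{S7}). The recent preprint \cite{Three} brings the number of unknowns down to three. Together with the theorem of Sun and Xie on five integer unknowns (see \cite{S27}), this gives $\forall^5\exists^3$. In all these results the universal quantifiers carry the unknowns of Hilbert's Tenth Problem over $\Z$. That problem is decidable in one unknown, so this method cannot reach $m=1$.

In 2026 OpenAI \cite{OAI1} gave a negative solution of Hilbert's Tenth Problem over $\Q$, and M. Bhargava and A. Burungale \cite{BB}, among others, showed that $\Z$ is diophantine over $\Q$. The smallest purely existential prefix that we have seen proved undecidable is $\exists^{17}$, due to Sun (see \cite{PN}).

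Our main result is as follows.

\begin{theorem}\label{thm:main}
There is no algorithm which, given $F\in\Z[x,y_1,y_2,y_3]$, decides whether
\[
\forall x\in\Q\ \exists y_1,y_2,y_3\in\Q\,[F(x,y_1,y_2,y_3)=0].
\]
\end{theorem}

In particular, it is undecidable whether a morphism from a (possibly reducible) threefold to the affine line is surjective on rational points. It is also undecidable whether two diophantine representations with three unknowns define the same subset of $\Q$.

The prefix $\forall\exists$ is decidable over $\Q$ by S.-P. Tung \cite{Tung}. So among the prefixes $\forall\exists^n$ only $\forall\exists^2$, which concerns families of curves, is left open. We expect it to be decidable, but we do not prove this. Nor do we improve the known bounds for purely existential prefixes.

We use neither the undecidability of Hilbert's Tenth Problem nor the $abc$ inequality. Our only input from the preprint literature is the following $2$-converse theorem \cite{OAI2}. For our purposes the finiteness of the $2$-primary Tate--Shafarevich groups would serve equally well.

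\begin{theorem}[OpenAI]\label{thm:conv}
Let $E/\Q$ be an elliptic curve with a rational point of order $2$. If its $2^\infty$-Selmer corank is $0$ or $1$, then the rank of $E(\Q)$ equals that corank.
\end{theorem}

The source of undecidability is the following theorem \cite{Sl}; see also \cite[Section 2]{BW}.

\begin{theorem}[Slobodsko\u\i]\label{thm:Sl}
No algorithm decides, given a finite group presentation and a word in its generators, whether the word is nontrivial in some finite quotient of the group.
\end{theorem}

Here is the idea. We color the primes occurring in $x-1,\ldots,x-2N$ according to the number in which they occur, and join two primes if they are quadratic nonresidues of each other. A rational point on the surface \eqref{eq:X} below determines a square class $d$, which is essentially a product of some of these primes. The class $d$ costs no unknown, so the surface quantifies over sets of vertices for free. Local solubility imposes linear equations over $\F_2$ on the set chosen. In this way finitely many surfaces detect every failure of the graph to describe a finite-dimensional representation of a given group.

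Kummer surfaces were used in \cite{BB}, following \cite{OAI1}, to test the parity of valuations, and graphs of Legendre symbols appear there as well. For descent on Enriques surfaces see \cite{HS}. Other sources are credited where they are used.

Throughout, $A\sim B$ means that $A$ and $B$ are nonzero and $A/B$ is a square in the field under discussion. We write $(\,,\,)_v\in\{\pm1\}$ for the Hilbert symbol, and put
$$G=\Q^\times/\Q^{\times2}\ \ \text{and}\ \ G_v=\Q_v^\times/\Q_v^{\times2}.$$
A square class, or a pair of square classes, is \emph{unramified} at $p$ if its $p$-adic valuations are even.

\section{Some sets with three unknowns}

Call a subset of $\Q$ a \emph{$3$-set} if it has the form
$$\{x\in\Q:\ \exists y_1,y_2,y_3\in\Q\,[F(x,y_1,y_2,y_3)=0]\}$$
with $F$ an integer polynomial. To compute a $3$-set means to compute such an $F$. A finite union of $3$-sets is a $3$-set, defined by the product of the polynomials.

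\begin{lemma}\label{lem:squares}
Given $A_1,A_2,A_3\in\Z[x,\sigma,\tau]$, one can compute $F\in\Z[x,\sigma,\tau,z]$ such that, for rational $x,\sigma,\tau$, the equation $F=0$ has a rational root $z$ if and only if $A_1,A_2,A_3$ are nonzero squares.
\end{lemma}

\begin{proof}
For $1\le k\le57$ put
$$\Phi_k(z)=\prod\big(z\pm\sqrt{A_1}\pm k\sqrt{A_2}\pm k^2\sqrt{A_3}\big),$$
where the product is over the eight choices of signs. Let $\Delta_k$ be $A_1A_2A_3$ times the discriminant of $\Phi_k$. Let $H_k$ be $2$ plus the sum of the squares of the coefficients of $\Phi_k$, so that $\Phi_k(H_k)\ne0$ by Cauchy's bound. Take $F=\prod_k\Phi_k(\Delta_kz+H_k)$.

Then $F$ has a rational root exactly when some $\Phi_k$ with $\Delta_k\neq0$ has one. In that case the eight roots of $\Phi_k$ are distinct, so every automorphism of $\overline\Q$ fixes each $\sqrt{A_i}$. Conversely, let the $A_i$ be nonzero squares. Each of the $28$ pairs of roots coincides for at most two values of $k$, so some $\Delta_k$ is nonzero.
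\end{proof}

\begin{lemma}\label{lem:poles}
{\rm (i)} For any $e\in\Z$ the set $\{x\in\Q:x\le e\}$ is a $3$-set.

{\rm (ii)} For any prime $\ell$ one can compute a $3$-set containing every $x$ with $v_\ell(x)\ge-2$ and no $x$ with $v_\ell(x)\le-5$.
\end{lemma}

\begin{proof}
(i) A rational number $c$ is nonnegative if and only if $c$ or $2c$ is a sum of three rational squares.

(ii) Take the quaternion algebra ramified exactly at $\ell$ and $\infty$. Its norm form on pure quaternions is a ternary form. By the Hasse--Minkowski theorem it represents $c>0$ if and only if $-c$ is not a square in $\Q_\ell$. Put $c=\ell+(\ell^3-1)\ell^8x^2$. If $v_\ell(x)\ge-2$, then $v_\ell(c)=1$. If $v_\ell(x)\le-5$, then $-c\in\ell^8x^2(1+\ell^3\Z_\ell)$ is a square.
\end{proof}

\begin{lemma}[Detecting an inert prime]\label{lem:inert}
Let $t\ne1$ be a squarefree integer. One can compute a finite set $B_t$ of primes, containing those dividing $2t$, and an equation in $u$ and three unknowns with the following property. If $u\in\Q$ is positive and is a square in $\Q_p$ for all $p\in B_t$, then the equation has a rational solution if and only if $v_p(u)$ is odd for some prime $p$ inert in $\Q(\sqrt t)$.
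\end{lemma}

\begin{proof}
Choose an odd inert prime $\ell$. Then choose a prime $q\equiv-\ell^2\pmod{(2t)^7}$ modulo which $-\ell$ is a nonresidue. Put $M=q+\ell^2$, and let $B_t$ consist of the prime divisors of $\ell qM$. The equation is
\begin{equation}\label{eq:chat}
y^2-tz^2=\ell fg,\quad\text{where}\ \ f=s^2+\ell^3u\ \ \text{and}\ \ g=s^2+\ell Mu.
\end{equation}
It defines a Ch\^atelet surface. Since $f$ and $g$ are irreducible in $\Q[s]$, the Brauer group modulo constants is generated by the quaternion class $(t,f)$; see \cite[Section 7.1]{Sk}. The Brauer--Manin obstruction is the only obstruction to the Hasse principle and to weak approximation \cite[Theorem 8.11]{CSS}. Hence \eqref{eq:chat} is soluble if and only if it has local solutions with $fg\ne0$ and $\prod_v(t,f)_v=1$.

At $\infty$ and at the split primes there are local solutions, and the symbol is $1$. At $p\in B_t$ we rescale the unknowns so that $u=1$.

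Let $p\mid2t$. If $v_p(s)\ge2$, then $f\sim\ell$. If $v_p(s)\le2$, then $g\sim1$. So solutions exist with $v_p(s)=2$, and every solution has $(t,f)_p=(t,\ell)_p$.

At an odd inert prime $p$, a value of $s$ gives a solution exactly when $v_p(\ell fg)$ is even, and the symbol is $(-1)^{v_p(f)}$. There are four cases.
\begin{itemize}
\item $p=\ell$. Then $v_p(s)=1$ gives a solution and $v_p(s)\ge2$ does not. So the symbol is $1$.
\item $p=q$. Then $v_p(f)$ is always even, and $v_p(s)<0$ gives a solution.
\item $p\nmid\ell q$ and $v_p(u)$ is even. We may take $u$ to be a unit, and then $g-f=\ell qu$ is a unit. So $v_p(f)$ is even whenever $v_p(fg)$ is. Again $v_p(s)<0$ gives a solution.
\item $v_p(u)$ is odd. Then $p\notin B_t$ and $v_p(f)=v_p(g)=\min(2v_p(s),v_p(u))$. Every $s$ gives a solution, and the symbol takes both values.
\end{itemize}
If the last case occurs, the product of the symbols can be made $1$. Otherwise it is always $\prod_{p\mid2t}(t,\ell)_p=(t,\ell)_\ell=-1$.
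\end{proof}

\begin{remark}
Lemma \ref{lem:squares} is an explicit case of \cite[Theorem 1.4]{DDF}. The idea of Lemma \ref{lem:poles}(ii) goes back to \cite{R49}. Lemma \ref{lem:inert} adapts Poonen's proof \cite{Po2} that the nonsquares are diophantine.
\end{remark}

\section{Simultaneous twists of two elliptic curves}

For $\lambda\in\Q\sm\{0,1\}$ and $n\neq0$, let $E_\lambda^n$ be the curve $ny^2=s(s-1)(s-\lambda)$. We recall the standard $2$-descent \cite[Chapter X]{Sil}. The Kummer map sends a point with $y\ne0$ to the pair of square classes
$$\big(ns,\ n(s-1)\big)=\big((s-1)(s-\lambda),\ s(s-\lambda)\big).$$
It sends the three points of order $2$ to
\begin{equation}\label{eq:tors}
(\lambda,-n),\qquad(n,1-\lambda),\qquad(n\lambda,\,n(\lambda-1)).
\end{equation}
Let $W_v(\lambda,n)\subseteq G_v^2$ be the image of $E_\lambda^n(\Q_v)$. This subgroup is its own orthogonal complement for the local Tate pairing
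$$\langle(a,b),(a',b')\rangle_v=(a,b')_v(a',b)_v.$$

Call an odd prime $p$ \emph{good} for $\lambda$ if $\lambda$ and $1-\lambda$ are $p$-adic units. For such $p$ we have:

(W1) If $v_p(n)$ is even, then $W_p(\lambda,n)$ is the group of unramified pairs.

(W2) If $v_p(n)$ is odd, then the nontrivial elements of $W_p(\lambda,n)$ are the three pairs \eqref{eq:tors}.

Put $\theta_1(a,b)=a$, $\theta_2(a,b)=b$, $\theta_3(a,b)=ab$, and
$$\kappa_1(\lambda)=\lambda,\qquad\kappa_2(\lambda)=1-\lambda,\qquad\kappa_3(\lambda)=\lambda(\lambda-1).$$
In the situation of (W2), the $j$th pair in \eqref{eq:tors} is the only one at which $\theta_j$ is unramified, and there $\theta_j$ takes the value $\kappa_j(\lambda)$.

\begin{lemma}\label{lem:symbols}
For any place $v$ and any $(a,b)\in W_v(\lambda,n)$, we have
\begin{gather}
(\lambda a,(1-\lambda)b)_v=1,\label{eq:quad}\\
(n,ab)_v=(a,-b)_v\ \ \text{and}\ \ (n,b)_v=(\lambda a,b)_v.\label{eq:rec}
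\end{gather}
\end{lemma}

\begin{proof}
The Kummer map is locally constant, so $(a,b)$ comes from a point with $y\ne0$. Then $s\sim na$, $s-1\sim nb$ and $s-\lambda\sim nab$. Apply the identity $(z,1-z)_v=1$ to $z=\lambda(s-1)/(s-\lambda)$, to $z=s$, and to $z=s/\lambda$.
\end{proof}

Now fix $\lambda_1,\lambda_2\in\Q\sm\{0,1\}$, classes $K_1,K_2\in G$, and nontrivial pairs $\eta_1,\eta_2\in G^2$. Let $R\subseteq G$ be generated by the four coordinates of $\eta_1$ and $\eta_2$. A \emph{datum} consists of a finite set $S\supseteq\{\infty,2,3\}$ of places and classes $n_v\in G_v$ $(v\in S)$ such that, for $i=1,2$:
\begin{itemize}
\item each prime outside $S$ is good for $\lambda_i$, and $K_i$ and $\eta_i$ are unramified there;
\item $\eta_i\in W_v(\lambda_i,K_in_v)$ for all $v\in S$.
\end{itemize}
Let $\Sel_i$ be the finite group of those $\xi\in G^2$ which are unramified outside $S$ and lie in $W_v(\lambda_i,K_in_v)$ for all $v\in S$. With $\omega_v$ denoting the local root number, put
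$$\varepsilon_i=\prod_{v\in S}\omega_v\big(E_{\lambda_i}^{K_in_v}\big)\,(K_in_v,-1)_v.$$
At a good prime $p\ge5$ we have $\omega_p(E_\lambda^n)=(n,-1)_p$; see \cite{Ro}. Hence $\varepsilon_i$ is the root number of $E_{\lambda_i}^{K_in}$ for every $n\in G$ having the classes $n_v$ on $S$.

\begin{proposition}\label{prop:twist}
Suppose that there is a datum such that, for $i=1,2$,

{\rm (a)} $\Sel_i\cap R^2=\{1,\eta_i\}$, where $R^2=R\times R$;

{\rm (b)} $\kappa_j(\lambda_i)\notin R$ for $j=1,2,3$;

{\rm (c)} $\varepsilon_i=-1$.

\noindent Then there is $n\in\Q^\times$ such that, for $i=1,2$, the pair $\eta_i$ is the image of a rational point of $E_{\lambda_i}^{K_in}$ with $y\ne0$.
\end{proposition}

\begin{proof}
{\it Step} 1. Adding a prime.

Let $\ell\notin S$ be a prime at which all elements of $R$ are squares. Adjoin $\ell$ to $S$, and let $n_\ell$ be either of the two classes of odd valuation. This gives a new datum, with groups $\Sel_i'$, which still satisfies (a)--(c).

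Let $\Lambda_i\subseteq G_\ell^2$ be the image of the group defined like $\Sel_i$ but with no condition at $\ell$. All the local conditions are self-dual, so Poitou--Tate duality gives $|\Lambda_i|=4$; cf.\ \cite[Section 3]{MR}. By \eqref{eq:quad} and Hilbert reciprocity, the elements of $\Lambda_i$ satisfy \eqref{eq:quad} at $\ell$, and they are mutually orthogonal.

Equation \eqref{eq:quad} has nine nontrivial solutions in $G_\ell^2$. They are partitioned among three subgroups of order $4$: the unramified pairs, and the two possible groups $W_\ell(\lambda_i,K_in_\ell)$. Therefore $\Lambda_i$ either equals one of these three subgroups or meets each of them in a line.

Let $\rho_i$ be the dimension of the image of $\Sel_i$ in $G_\ell^2$. This image is the unramified part of $\Lambda_i$, and
$$\dim\Sel_i'=\dim\Sel_i-\rho_i+\dim\big(\Lambda_i\cap W_\ell(\lambda_i,K_in_\ell)\big).$$
For either choice of $n_\ell$, the dimension drops by $2$ if $\rho_i=2$ and is unchanged if $\rho_i=1$. If $\rho_i=0$, it is unchanged for one of the two choices. So when $\rho_i\ge1$ for one index $i$, we may and do choose $n_\ell$ so that neither dimension increases.
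\medskip

{\it Step} 2. Making both groups small.

Suppose that $\dim\Sel_i\ge3$. Let $G(S)\subseteq G$ be the group of classes unramified outside $S$. By Dirichlet's theorem, each character $\chi$ of $G(S)/R$ is the Legendre symbol at a prime $\ell$ as in Step 1. Then $\rho_i$ is the rank of the induced map $\chi:\Sel_i\to\{\pm1\}^2$. These maps form an $\F_2$-vector space, and by (a) their common kernel is $\{1,\eta_i\}$. In particular the nonzero maps do not all have the same kernel unless they have rank $2$.

Call $\Sel_i$ \emph{flat} if $\theta_j(\Sel_i)\subseteq R$ for some $j$. Suppose first that it is not flat. If all nonzero maps had rank $1$, they would share neither a kernel nor an image. Two of them would then differ in both kernel and image, and their sum would have rank $2$. So some map has rank $2$, and Step 1 lowers $\dim\Sel_i$.

Suppose now that $\theta_j(\Sel_i)\subseteq R$. By (b) we can choose $\chi$ nontrivial on $\Sel_i$ with $\chi(\kappa_j(\lambda_i))=-1$. Then $\rho_i=1$, and some $\xi'\in\Sel_i'$ is nontrivial at $\ell$. There $\xi'$ is orthogonal to the image of $\Sel_i$, which is the unramified line in $\ker\theta_j$. This means that $\theta_j(\xi')$ is unramified at $\ell$. Hence $\theta_j(\xi')\sim\kappa_j(\lambda_i)$ is a nonsquare at $\ell$, and so $\theta_j(\xi')\notin R$.

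The group $\Sel'_i$ also contains the kernel of $\chi$ on $\Sel_i$, and thus an element $\xi\in\Sel_i\sm R^2$. Since $\theta_j(\xi)\in R$, the other two values $\theta_k(\xi)$ are outside $R$. So $\Sel_i'$ is not flat, and one more prime lowers its dimension.

After finitely many steps, both groups have dimension at most $2$.
\medskip

{\it Step} 3. A global twist.

By Dirichlet's theorem there is $n\in G$ having the classes $n_v$ on $S$ and ramified at exactly one prime $\ell\notin S$. Let $c$ be a coordinate of $\eta_i$. By \eqref{eq:rec} and reciprocity, $\prod_{v\in S}(K_in_v,c)_v=1$. Also $\prod_{v\in S}(K_i,c)_v=1$. Hence $(n,c)_\ell=1$, so $\ell$ is a prime as in Step 1.

Adjoin $\ell$ with $n_\ell=n$. Then $\Sel_i'$ is the $2$-Selmer group of $E=E_{\lambda_i}^{K_in}$. It contains $\eta_i$ and has dimension at most $4$. By the Cassels--Tate pairing this dimension is $2+r+2k$, where $r$ is the $2^\infty$-Selmer corank and $k\ge0$. By (c) and Monsky's parity theorem \cite{Mo}, $r$ is odd. Thus $r=1$ and $k=0$.

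By Theorem \ref{thm:conv}, $E(\Q)$ has rank $1$, so it maps onto $\Sel_i'$. Finally, $\eta_i$ is nontrivial and unramified at $\ell$, so it does not come from $E[2]$.
\end{proof}

\begin{remark}
This is a form of Swinnerton-Dyer's descent-fibration method, and the statement is close to the theorem of Skorobogatov and Swinnerton-Dyer \cite{SSD} on Kummer surfaces. We have included a proof because we need these particular hypotheses. Changing one local condition at a time follows \cite{MR,HaS}, and \eqref{eq:quad} is an instance of the quadratic forms of \cite{PR}.
\end{remark}

\section{Colored primes and a family of surfaces}

Fix $N\ge2$, and call $1,\ldots,N$ \emph{colors}. Let $\Sigma_0$ be the set of primes not exceeding $2N+11$. For each color $c$ choose primes
$$r_{c,1}\equiv r_{c,3}\equiv269\pmod{1320}\ \ \text{and}\ \ r_{c,2}\equiv r_{c,4}\equiv79\pmod{1320},$$
and put $a_c=r_{c,1}r_{c,2}r_{c,3}r_{c,4}$. Then choose primes $w_c,w_c'\equiv1\pmod{1320}$ modulo which all of $a_1,\ldots,a_N$ are nonresidues. We take all these primes distinct and outside $\Sigma_0$. Since $1320=8\cdot3\cdot5\cdot11$, quadratic reciprocity gives the following Legendre symbols.
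\begin{equation}\label{eq:table}
\begin{array}{c|ccccc}
\text{modulus}&-1&2&3&5&11\\ \hline
5&+&-&-&&+\\
r_{c,1},\ r_{c,3}&+&-&-&+&+\\
r_{c,2},\ r_{c,4}&-&+&-&+&+\\
w_c,\ w'_c&+&+&+&+&+
\end{array}
\end{equation}
The numbers $a_c,w_c,w_c'$ are squares at each place in $S_0=\{\infty,2,3,5,11\}$.

Let $\Sigma_c$ be the set of the six primes chosen for $c$, and let $\Sigma=\Sigma_0\cup\Sigma_1\cup\cdots\cup\Sigma_N$. Consider a prime $p\notin\Sigma$ modulo which every element of
$$T_c=\{-1\}\cup(\Sigma\sm\Sigma_c)\cup\{\ell\ell':\ \ell,\ell'\in\Sigma_c,\ \ell\ne\ell'\}$$
is a residue. Then $p\equiv1\pmod8$. Either all elements of $\Sigma_c$ are residues modulo $p$, and we call $p$ \emph{neutral}, or all are nonresidues, and we call $p$ \emph{$c$-visible}. Being neutral does not depend on $c$. Let $\Sigma'$ be the union of $\Sigma$ and the sets $B_t$ of Lemma \ref{lem:inert} for $t\in\bigcup_cT_c$.

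For $x\in\Q$ with $x>2N$, put
$$u_c=\frac{x-2c+1}{x-2c}.$$
A prime $p$ has \emph{color} $c$ if $v_p(u_c)$ is odd. Call $x$ \emph{admissible} if $x>2N$, if $v_\ell(x)\le-3$ for all $\ell\in\Sigma'$, and if for each $c$ every prime of color $c$ is neutral or $c$-visible. For admissible $x$, let $P_c$ be the set of $c$-visible primes of color $c$, and write $P_I=\bigcup_{c\in I}P_c$. We shall constantly use the following two facts.

(A1) Each $u_c$ is positive and lies in $1+\ell^3\Z_\ell$ for all $\ell\in\Sigma'$.

(A2) At a prime $p$ of color $c$, the numbers $-1,2,3,5,11$, all $a_m$, and all $u_{c'}$ with $c'\ne c$ are squares of units.

\noindent For the last claim in (A2), note that $x\equiv2c-1$ or $2c\pmod p$. So $u_{c'}$ is congruent to a quotient of nonzero integers whose prime factors lie in $\Sigma_0$. In particular, a prime has at most one color.

\begin{lemma}\label{lem:adm}
One can compute a $3$-set $D_0$ which contains every non-admissible $x$, and contains no admissible $x$ with $v_\ell(x)\le-5$ for all $\ell\in\Sigma'$.
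\end{lemma}

\begin{proof}
Take the union of $\{x\le2N\}$, the sets of Lemma \ref{lem:poles}(ii) for $\ell\in\Sigma'$, and the sets defined by \eqref{eq:chat} with $u=u_c$ and $t\in T_c$, after clearing denominators. If $x$ avoids the sets of the first two kinds, then (A1) holds and Lemma \ref{lem:inert} applies.
\end{proof}

A \emph{test} is a quadruple $(I,J,m,\gamma)$, where $I$, $J$ and $\{m\}$ are pairwise disjoint sets of colors, of one of three types:
\begin{itemize}
\item type 1: $\gamma=w_m$;
\item type 2: $\gamma=w_mw_m'$;
\item type 3: $\gamma=w_mw_c$, where $I=\{c\}$ and $J=\emptyset$.
\end{itemize}
Given a test, put
$$a=a_m,\qquad\alpha=\gamma u_m,\qquad\beta=5\prod_{j\in J}u_j,\qquad\lambda=11\prod_{i\in I}u_i^2.$$
We say that $x$ \emph{triggers} the test if there are $\sigma,\tau\in\Q$ with
\begin{equation}\label{eq:X}
(\tau-1)(\tau-3)\sim a,\qquad(\sigma-1)(\sigma-\lambda)\,\tau(\tau-3)\sim\alpha,\qquad\sigma\tau\sim\beta.
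\end{equation}
By Lemma \ref{lem:squares} we can compute a $3$-set whose elements $x>2N$ are exactly those that trigger the test.

\begin{remark}
The surface $\cX$ defined by \eqref{eq:X} is birational to an Enriques surface. Fixing the square class $d$ of $\tau(\tau-3)$ selects a twist of its K3 double cover, which is a Kummer surface. This is the geometry behind the next two sections, but the proofs do not use it.
\end{remark}

\section{Producing rational points}

\begin{proposition}\label{prop:points}
Let $x$ be admissible, let $(I,J,m,\gamma)$ be a test, and let $p\in P_m$. Let $Q$ be a set of primes with colors in $I$, at each of which $\gamma$ is a square, and put $d=p\prod_{q\in Q}q$. Suppose that $\alpha d$ is a square in $\Q_p$, and that $d$ is a square at every prime whose color is in $J$. Then $x$ triggers the test.
\end{proposition}

\begin{proof}
Put $\delta=\alpha d$ and $K=\beta\delta a$, and write $r_k=r_{m,k}$ and $w=w_m$. The numbers $\delta,a,d$ are squares at the places of $S_0$. At each $r_k$ and at $w$, the number $d$ is a nonsquare unit. These five primes are good for $\lambda$, and $\lambda$ is a square at them, since $\lambda\equiv11$ there.
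\medskip

{\it Step} 1. Local solutions.

For every place $v$ we choose $n_v,b_v\in G_v$ with
\begin{equation}\label{eq:local}
(\delta,b_v)\in W_v(\lambda,n_v)\ \ \text{and}\ \ (a,d)\in W_v(3,Kn_v).
\end{equation}
\begin{itemize}
\item For $v\in S_0$ take $b_v=1$ and any $n_v$.
\item For $v=r_k$ take $n_v=\beta\delta$ and $b_v=1$. The first condition holds by (W1). Also $Kn_v\sim a$ and $d\sim-2$, so $(a,d)$ is the second pair in \eqref{eq:tors}.
\item For $v=p$ take $n_v=\beta d$ and $b_v=1$. Then $\delta\sim1$ and $Kn_v\sim d$, so $(a,d)=(3,-Kn_v)$ by (A2).
\item For $v=q\in Q$ take $n_v=1$. Here $\alpha,\beta,a$ are squares, so again $(a,d)=(3,-Kn_v)$. The number $\lambda$ is a square of nonzero valuation, and $v_q(\delta)=1$. Choose $s\sim\delta$ with $v_q(s)=\pm1$, the sign being that of $v_q(\lambda)$. Then $s(s-1)(s-\lambda)\sim1$. This gives a point of $E_\lambda^1(\Q_q)$ whose image has first coordinate $\delta$, and we let $b_v$ be the second coordinate.
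\item For any other prime take $n_v=\delta$ and $b_v=1-\lambda$. The first condition holds by \eqref{eq:tors}, and $Kn_v\sim\beta a$. If $\beta$ has even valuation, the second condition holds by (W1). Otherwise the prime has a color in $J$, and $(a,d)$ is trivial there.
\end{itemize}
Let $S$ consist of $S_0$ and the primes at which one of $\lambda,1-\lambda,\beta,\delta,a,d$ is not a unit.
\medskip

{\it Step} 2. A global class $b$.

Put $\psi(c)=\prod_{v\in S}(b_v,c)_v$. By \eqref{eq:quad} and reciprocity, $\psi(\lambda\delta)=1$ for any choices satisfying \eqref{eq:local}. The group $W_w(\lambda,n_w)$ contains $(1,-n_w)$, and $n_w=\delta$ has odd valuation at $w$. So we may multiply $b_w$ by $-n_w$, which changes $\psi(d)$. By (W1) we may then multiply $b_{r_1}$ by a nonsquare unit, which changes $\psi(a)$ but not $\psi(d)$. Thus we can arrange that $\psi(a)=\psi(d)=1$.

The classes $-1,2,3,\lambda,\delta,a,d$ are independent in $G$, as one sees from the valuations at $11,w,r_1,p$. So we can choose primes $\ell_1,\ell_2\notin S$ such that
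\begin{itemize}
\item at both, $2,a,d$ are squares and $\lambda,\delta$ are nonsquares;
\item $-1$ and $3$ are squares at $\ell_1$ and nonsquares at $\ell_2$.
\end{itemize}
By Dirichlet's theorem there is $b\in G$ having the classes $b_v$ on $S$ and ramified outside $S$ exactly at $\ell_1,\ell_2$ and one further prime $\ell_3$. By reciprocity $\lambda\delta,a,d$ are squares at $\ell_3$, as they are at $\ell_1$ and $\ell_2$.

Put $n_{\ell_k}=-b$. At $\ell_k$ we have $(\delta,b)=(\lambda,-n_{\ell_k})$, and $(a,d)$ is trivial. So $S\cup\{\ell_1,\ell_2,\ell_3\}$ and the $n_v$ form a datum for
$$(\lambda_1,K_1,\eta_1)=(\lambda,1,(\delta,b))\ \ \text{and}\ \ (\lambda_2,K_2,\eta_2)=(3,K,(a,d)),$$
with $R=\langle\delta,b\rangle\times\langle a,d\rangle$.
\medskip

{\it Step} 3. The hypotheses of Proposition \ref{prop:twist}.

For (a), let $\xi\in\Sel_i\cap R^2$. Write $\xi=\xi'\xi''$ with $\xi'\in\langle\delta,b\rangle^2$ and $\xi''\in\langle a,d\rangle^2$. At $\ell_1$ and $\ell_2$ the pair $\xi''$ is trivial, the group $\langle\delta,b\rangle$ maps isomorphically onto the local square classes, and (W2) applies. An element of $\langle\delta,b\rangle$ unramified at these primes is $1$ or $\delta$. So it has the same Legendre symbol at both.

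If $i=2$ and $\xi'\ne1$, then some $\theta_j(\xi')$ is unramified at both primes and locally equal to $\kappa_j(3)\in\{3,-2,6\}$. But each of these numbers has different symbols at $\ell_1$ and $\ell_2$. Hence $\xi'=1$.

If $i=1$, multiply $\xi$ by $\eta_1$ if necessary so that $\theta_2(\xi')\in\langle\delta\rangle$. If now $\xi'\ne1$, then $\xi'=(-b,1-\lambda)$ at both primes. So $b\,\theta_1(\xi')\sim-1$ at both, which is again impossible.

It remains to treat $\xi\in\langle a,d\rangle^2$. For $i=1$, (W1) at $r_1$ gives $\xi\in\langle d\rangle^2$, and then (W2) at $w$ gives $\xi=1$. For $i=2$, multiply by $\eta_2$ if necessary so that $\theta_1(\xi)\in\langle d\rangle$. The group $\langle a,d\rangle$ maps isomorphically onto the square classes at $r_1$ and at $r_2$. If $\xi\ne1$, then (W2) gives $\xi=(3,-a)$ at both primes. So $a\,\theta_2(\xi)\in\langle d\rangle$ is locally equal to $-1$ at both, contrary to \eqref{eq:table}. This proves (a).

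For (b), note that each $\kappa_j(\lambda_i)$ is unramified at $\ell_1$. If it were in $R$, it would lie in $\langle\delta,a,d\rangle$ and be a square in $\Q_2$ and in $\Q_{11}$. But $3,-2,6$ are nonsquares in $\Q_2$, and
$$v_{11}(\lambda)=v_{11}(\lambda(\lambda-1))=v_2(1-\lambda)=1.$$

For (c), recall that $n_3$ and $n_{11}$ are still free; the proof of (a) did not use them. Take $Kn_3$ and $n_{11}$ to be units. The second curve then has multiplicative reduction at $3$. Multiplying $n_3$ by a nonsquare unit interchanges split and nonsplit reduction, and so changes $\varepsilon_2$. At $11$ the first curve has multiplicative reduction and the second has good reduction. So the choice of $n_{11}$ changes $\varepsilon_1$ and leaves $\varepsilon_2$ fixed. Thus we can arrange (c).
\medskip

Proposition \ref{prop:twist} now gives $n$ and two rational points. Their abscissas $\sigma$ and $\tau$ satisfy
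$$n\sigma\sim(\sigma-1)(\sigma-\lambda)\sim\delta,\qquad Kn\tau\sim(\tau-1)(\tau-3)\sim a,\qquad\tau(\tau-3)\sim d.$$
Since $\delta d\sim\alpha$ and $K\delta a\sim\beta$, they satisfy \eqref{eq:X}.
\end{proof}

\section{Realizing a prescribed graph}

Let $\Gamma$ be a finite graph whose vertices are colored by $1,\ldots,N$. Call $\Gamma$ \emph{even} if no edge joins two vertices of the same color, each color class has even size, and each vertex has an even number of neighbors of each color.

Given an even graph, use Dirichlet's theorem to replace the vertices one at a time by distinct primes outside $\Sigma'$. We require that a vertex of color $c$ be $c$-visible, and that two vertices be nonresidues of each other exactly when they are adjacent. Let $L_{2c-1}$ be the product of the vertices of color $c$, and put $L_{2c}=1$.

\begin{lemma}\label{lem:realize}
There is an admissible $x$, with $v_\ell(x)\le-5$ for all $\ell\in\Sigma'$, such that
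$$u_c=L_{2c-1}\,h_{2c-1}/h_{2c}\qquad(1\le c\le N).$$
Here $h_1,\ldots,h_{2N}$ are neutral primes which are residues modulo every vertex. In particular, $P_c$ is the set of vertices of color $c$, and $u_c\sim p$ in $\Q_p$ for $p\in P_c$.
\end{lemma}

\begin{proof}
We seek $x=A/B$ with integers $A>2NB>0$ satisfying
\begin{align*}
(A,B)&\equiv(1,0)\pmod{\ell^5}&&\text{for }\ell\in\Sigma',\\
(A,B)&\equiv(2c-1+L_{2c-1},\,1)\pmod{p^2}&&\text{for each vertex $p$ of color $c$}.
\end{align*}
On this coset of a lattice, the numbers $h_e=(A-eB)/L_e$ $(1\le e\le2N)$ are integral affine-linear forms. Their linear parts are pairwise independent, and they are positive on the given cone. They are units at the primes in the congruences. At any other prime they are all units when $(A,B)\equiv(1,0)$. By the theorem of Green, Tao and Ziegler on linear equations in primes \cite{GT,GT2,GTZ}, we can make all $h_e$ prime.

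Since the color classes have even size, $L_e$ is a square in $\Q_\ell$ for every $\ell\in\Sigma$. Hence so is $h_e$, and $h_e$ is neutral by reciprocity. Let $p$ be a vertex of color $c$. Then $h_{2c-1}\equiv1\pmod p$. For $e\ne2c-1$ we have $h_eL_e\equiv2c-1-e\pmod p$. The right side is a residue, and so is $L_e$ because $\Gamma$ is even. The remaining assertions follow.
\end{proof}

\begin{proposition}\label{prop:nopoints}
Let $x$ be as in Lemma \ref{lem:realize}. Then $x$ triggers no test of type 3. If it triggers a test $(I,J,m,\gamma)$ of type 1 or 2, then there is $D\subseteq P_I\cup P_J\cup P_m$ such that

{\rm (i)} $|D\cap P_m|$ is odd;

{\rm (ii)} each vertex in $P_J$ has an even number of neighbors in $D$;

{\rm (iii)} for type 1, each vertex in $D\cap P_m$ has an odd number of neighbors in $D$.
\end{proposition}

\begin{proof}
Let $\sigma,\tau$ satisfy \eqref{eq:X} for a test of any type. Put $d=\tau(\tau-3)$ and $\delta=(\sigma-1)(\sigma-\lambda)$. Thus $\delta\sim\alpha d$ and $\sigma\sim\beta\tau$. Comparing valuations gives two facts in $\Q_p$.

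(L1) Let $p\nmid6a$. If $v_p(d)$ is odd, then $v_p(\tau)$ is positive and odd, $a\sim3$, and $d\sim-3\tau$. If $v_p(d)$ is even and $v_p(\tau)$ is odd, then $v_p(\tau)<0$ and $d\sim1$.

(L2) Let $p$ be odd and $v_p(\lambda)=0$. If $v_p(\sigma)$ is odd, then $\delta\sim1$ or $\delta\sim\lambda$. If $v_p(\delta)$ is odd, then $\sigma\sim1$ or $\sigma\sim\lambda$.

We first locate the primes at which $d$ is ramified. Suppose that $p\nmid6a$ and that $\alpha,\beta,\lambda$ are units at $p$. If $v_p(d)$ were odd, then $v_p(\sigma)$ and $v_p(\delta)$ would both be odd by (L1), contrary to (L2). At $5$ and at the primes dividing $\gamma$ we have $a\not\sim3$, so $d$ is unramified there too.

Let $r\mid a$. The first condition in \eqref{eq:X} gives $\tau\equiv1$ or $3\pmod r$. In the second case $v_r(d)$ and $v_r(\delta)$ are odd, so $\sigma\sim1$ by (L2). But $\sigma\sim\beta\tau\sim3$ is a nonsquare by \eqref{eq:table}. Hence $\tau\equiv1\pmod r$, and $d\sim-2$ is a nonsquare unit at $r$.

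Therefore
$$d\sim d_0\,h\prod_{p\in D}p\quad\text{in }\Q,$$
where $d_0\in\langle-1,2,3,11\rangle$, the number $h$ is a product of some of the $h_e$, and $D\subseteq P_I\cup P_J\cup P_m$.

At $5$, one of $\sigma,\tau$ has odd valuation, while $\alpha$ and $\lambda$ are squares of units. So $d$ is a square in $\Q_5$ by (L1) and (L2). By \eqref{eq:table}, $d_0$ has the same Legendre symbol at $5$ and at $r_{m,1}$. So do $h$ and the vertices outside $P_m$, whereas a vertex in $P_m$ has different symbols at the two primes. Since $d$ is a nonsquare at $r_{m,1}$, we obtain (i).

Let $p$ be a vertex. Then $d_0h$ is a square at $p$. So in $\Q_p$ we have $d\sim1$ or $d\sim p$ exactly when $p$ has an even number of neighbors in $D$.

Let $p\in P_J$. Then $\alpha$ and $\lambda$ are squares of units, and $\beta\sim p$. If $p\notin D$, the argument used at $5$ gives $d\sim1$. If $p\in D$, then $\tau\sim d$ by (L1) and $\sigma\sim1$ by (L2), so $d\sim\beta\sim p$. This proves (ii).

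Let $p\in D\cap P_m$. Then $v_p(\sigma)$ is odd by (L1), so $1\sim\delta\sim\gamma pd$ by (L2). For types 1 and 3 the number $\gamma$ is a nonsquare unit at $p$. Hence $p$ has an odd number of neighbors in $D$, which proves (iii).

Finally, let the test be of type 3. By (i) and the last paragraph, some vertex of $D\cap P_m$ has a neighbor $q\in D$, and necessarily $q\in P_c$. At $q$ we have $v_q(\lambda)=2$, $\sigma\sim\tau\sim d$ and $\delta\sim\gamma d$. Both $v_q(\sigma)$ and $v_q(\delta)$ are odd, which forces $v_q(\sigma)=1$. Then $\delta\sim-\sigma\sim d$, so $\gamma=w_mw_c$ is a square at $q$. This is false, because $q$ is $c$-visible.
\end{proof}

\section{An undecidable problem on subspaces}

A \emph{subspace system} is a finite list of conditions on $U_1,\ldots,U_k$, each of the form
\begin{equation}\label{eq:sys}
U_i\subseteq\sum_{j\in J}U_j\qquad\text{or}\qquad U_i\cap\sum_{j\in J}U_j=0,\qquad\text{where }i\notin J.
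\end{equation}
It is \emph{solvable} if it is satisfied by subspaces of a finite-dimensional $\F_2$-vector space with $U_1\ne0$.

\begin{lemma}\label{lem:subspace}
The solvability of subspace systems is undecidable.
\end{lemma}

\begin{proof}
Start with a presentation and a word as in Theorem \ref{thm:Sl}. After adding generators, we may assume that the generators are $g_0,\ldots,g_s$ and that the word is $g_1$. We may also assume that every relation has the form $g_ig_j=g_l$, and that all $g_0g_j=g_j$ and $g_jg_0=g_j$ are among the relations.

Introduce subspaces $A,B,C$, and require $A\cap(B+C)=0$ and $B\cap C=0$. A subspace $Z$ is the graph $\{z+\phi z:z\in A\}$ of an isomorphism $\phi:A\to B$ exactly when
$$Z\subseteq A+B,\quad A\subseteq Z+B,\quad B\subseteq Z+A,\quad Z\cap A=0,\quad Z\cap B=0.$$
In this way introduce, for $0\le i\le s$, the graphs $Z_i,Z_i',Z_i''$ of isomorphisms
$$\phi_i:A\to B,\qquad\phi'_i:B\to C,\qquad\phi''_i:A\to C.$$
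For each relation $g_ig_j=g_l$ require $Z_l''\subseteq Z_i+Z_j'$, which says that $\phi_l''=\phi_j'\phi_i$. Finally require $U_1\subseteq Z_1$ and $U_1\cap Z_0=0$.

In a solution we have $\phi_j'\phi_0=\phi''_j=\phi_0'\phi_j$. Hence the automorphisms $\pi_j=\phi_0^{-1}\phi_j$ of $A$ satisfy $\pi_l=\pi_j\pi_i$ for every relation. They define a right action of the group on the finite set $A$, and $U_1\ne0$ gives $\pi_1\ne1$.

Conversely, suppose that $g_1$ is nontrivial in a finite quotient $H$. Let $A,B,C$ be three copies of $\F_2[H]$, and let $\phi_i,\phi_i',\phi_i''$ be right multiplication by $g_i$. For $U_1$ take a line in $Z_1$ not contained in $Z_0$.
\end{proof}

\begin{remark}
This is von Staudt's encoding of multiplication. For its use in word problems for lattices of subspaces, see Lipshitz \cite{Li}.
\end{remark}

\section{Proof of Theorem \ref{thm:main}}

Fix a subspace system in $U_1,\ldots,U_k$. We shall compute a $3$-set $\mathcal D$ such that
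\begin{equation}\label{eq:goal}
\mathcal D\ne\Q\quad\Longleftrightarrow\quad\text{the system is solvable}.
\end{equation}
By Lemma \ref{lem:subspace}, this proves the theorem.

Take $N=2k+1$ colors, and divide them into two \emph{sides}, $X_1,\ldots,X_k$ and $Y_0,Y_1,\ldots,Y_k$. Given a colored graph, let $V_c$ be the $\F_2$-vector space whose basis is the set of vertices of color $c$. Adjacency defines a symmetric bilinear form on $\bigoplus_cV_c$. Say that the graph \emph{satisfies} a triple $(I,J,m)$ if every vector of $\bigoplus_{c\in I}V_c$ that is orthogonal to all $V_j$ $(j\in J)$ is orthogonal to $V_m$. Let $\mathcal T$ consist of the following triples.
\begin{itemize}
\item[(T1)] $(\{c\},\emptyset,m)$, for distinct colors $c,m$ on the same side.
\item[(T2)] $(\{X_j\},\emptyset,Y_i)$ and $(\{X_i\},\{Y_i\},Y_0)$, for $i,j\ge1$ with $j\ne i$.
\item[(T3)] $(\{Y_0\},\{X_j:j\in J\},X_i)$, for each inclusion in \eqref{eq:sys}.
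\item[(T4)] $(\{X_j:j\in J\cup\{i\}\},\{Y_0\},Y_i)$, for each intersection condition in \eqref{eq:sys}.
\end{itemize}
In every triple $(I,J,m)\in\mathcal T$, the colors in $J\cup\{m\}$ lie on one side.

Let $\mathcal D$ be the union of the set $D_0$ of Lemma \ref{lem:adm}, the set
$$D_1=\{x:\ \exists y,z\in\Q\,[y^2-w_{X_1}z^2=u_{X_1}]\},$$
and the sets of those $x$ which trigger one of the following tests:
\begin{itemize}
\item the tests $(I,J,m,w_m)$ of type 1 with $(I,J,m)\in\mathcal T$;
\item the test $(\emptyset,\{Y_0\},X_1,w_{X_1}w'_{X_1})$ of type 2;
\item all tests of type 3.
\end{itemize}
Since $D_0$ contains every $x\le2N$, clearing denominators does not change the union. So we can compute $\mathcal D$ as a $3$-set.
\medskip

{\it Case} 1. The system is solvable.
\medskip

Let $U_1,\ldots,U_k\subseteq V$ be a solution. As vertices of color $X_i$ take two copies of a basis of $U_i$. As vertices of color $Y_0$ take two copies of a basis of $V^*$. As vertices of color $Y_i$ $(i\ge1)$ take two copies of a basis of $U_i^*$. Join a vector of color $X_i$ to a functional of color $Y_0$ or $Y_i$ when the functional takes the value $1$ on it, and draw no other edges.

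This graph is even, and it satisfies (T1) and (T2) by construction. It satisfies (T3), because a functional vanishing on all $U_j$ $(j\in J)$ vanishes on $U_i$. It satisfies (T4), because a vanishing sum of vectors from the $U_j$ $(j\in J\cup\{i\})$ has zero $U_i$-term.

Let $x$ be given by Lemma \ref{lem:realize}. Then $x\notin D_0$. A vertex of color $X_1$ is inert in $\Q(\sqrt{w_{X_1}})$ and occurs to the first power in $u_{X_1}$, so $x\notin D_1$. We now apply Proposition \ref{prop:nopoints}, by which $x$ triggers no test of type 3.

Suppose that $x$ triggers one of our tests of type 1. There are no edges inside $P_J\cup P_m$. By (ii), the sum of the vertices in $D\cap P_I$ is orthogonal to every $V_j$ $(j\in J)$. By (i) and (iii), it is not orthogonal to $V_m$. This is impossible, since the graph satisfies $(I,J,m)$.

Suppose that $x$ triggers the test of type 2. By (ii), the vectors in $D\cap P_{X_1}$ have sum zero in $V$. So $D$ contains both copies or neither copy of each basis vector of $U_1$, contrary to (i).

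Therefore $x\notin\mathcal D$.
\medskip

{\it Case} 2. There is a rational number $x\notin\mathcal D$.
\medskip

Then $x$ is admissible. Consider the graph on $\bigcup_cP_c$ in which two primes are adjacent when they are nonresidues of each other. We apply Proposition \ref{prop:points} four times.

First, let $p\in P_m$ and $c\ne m$. Take the test $(\{c\},\emptyset,m,w_mw_c)$ with $Q=\emptyset$. It is not triggered, so $\gamma u_mp$ is a nonsquare in $\Q_p$. Since $\gamma$ is a nonsquare unit there and $v_p(u_m)$ is odd, we get
\begin{equation}\label{eq:own}
u_m\sim p\ \ \text{in }\Q_p\qquad(p\in P_m).
\end{equation}

Second, take the same test with $Q=\{q\}$, where $q$ is a neutral prime of color $c$. Then $\gamma u_mpq$ is a nonsquare in $\Q_p$. By \eqref{eq:own} and reciprocity,
\begin{equation}\label{eq:neutral}
\text{each $p\in P_m$ is a square at every neutral prime of color $c\ne m$.}
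\end{equation}

Third, we show that the graph satisfies every $(I,J,m)\in\mathcal T$, beginning with the triples (T1). If not, there are $Q\subseteq P_I$ and $p\in P_m$ such that $p$ has an odd number of neighbors in $Q$, while each vertex of $P_J$ has an even number. Put $d=p\prod_{q\in Q}q$ and $\gamma=w_m$. Then $\gamma$ is a square at the primes of $Q$, and $\gamma u_md$ is a square in $\Q_p$ by \eqref{eq:own}. At the neutral primes with color in $J$, the number $d$ is a square by \eqref{eq:neutral}. It is also a square at the primes of $P_J$, because $p$ has no neighbor in $P_J$. (This is vacuous for (T1), and follows from (T1) for the other triples.) So $x$ triggers the test $(I,J,m,w_m)$, a contradiction.

Fourth, every $p\in P_{X_1}$ has a neighbor in $P_{Y_0}$. Otherwise \eqref{eq:own} and \eqref{eq:neutral} show that $d=p$ satisfies the hypotheses of Proposition \ref{prop:points} for the test of type 2.

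Moreover $P_{X_1}\ne\emptyset$. Indeed, if every prime of color $X_1$ were neutral, then by (A1) the number $u_{X_1}$ would be a norm from $\Q(\sqrt{w_{X_1}})$ at every place. The Hasse--Minkowski theorem would then give $x\in D_1$.

Let $U_i$ be the image of $V_{X_i}$ in the dual of $V_{Y_0}$ under the bilinear form. We have just shown that $U_1\ne0$. The triples (T3) give the inclusions in \eqref{eq:sys} by passing to annihilators. For an intersection condition, let $z_j\in V_{X_j}$ $(j\in J\cup\{i\})$ have sum orthogonal to $V_{Y_0}$. By (T4) the sum is orthogonal to $V_{Y_i}$. By (T2) the vector $z_i$ is then orthogonal to $V_{Y_i}$, and hence to $V_{Y_0}$. Thus $U_i\cap\sum_{j\in J}U_j=0$, and the system is solvable.

This proves \eqref{eq:goal}, and hence Theorem \ref{thm:main}. \qed

\end{document}
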